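# Singular G₂-instantons on a compact manifold with holonomy G₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-energy G₂-instanton with a non-removable singularity along a circle, on a compact 7-manifold with holonomy exactly G₂. It persists under every small coclosed perturbation of the G₂-structure, so singular instantons cannot be avoided by choosing the structure generically. We also prove that G₂-instantons with Fubini–Study singularities along curves have a Fredholm deformation theory of index zero, in which the curve moves and no derivatives are lost.

## 1. Introduction

A G₂-structure φ on an oriented 7-manifold $Y$ is determined by its 4-form $\psi=*\varphi$. It is *coclosed* if $d\psi=0$. A *G₂-instanton* is a connection with $F_A\wedge\psi=0$. The programme of Donaldson–Thomas and Donaldson–Segal [DT, DS] aims to count these. Tian's compactification [Ti] includes instantons with singularities, conjecturally of codimension at least six. It is therefore a basic question whether instantons singular along curves exist on compact manifolds with holonomy G₂, and whether they survive perturbation.

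### Previous results

- Smooth instantons on such manifolds have been constructed by gluing; see [Wal, SW, P, G].
- Bando–Siu [BS] give singular instantons on products of a circle with a Calabi–Yau threefold. These have smaller holonomy.
- Jacob–Walpuski [JW] extended [BS] to asymptotically cylindrical manifolds, as a first step towards singular instantons with full holonomy.
- For *isolated* singularities there is a Fredholm theory, due to Wang [W1] in dimension seven and Gutwein–Wang [GW] in dimension six. The latter show that, among irreducible $\mathbb PU(n)$ cones, only the Fubini–Study cone gives non-negative virtual dimension.
- For singularities along circles, Wang computed the indicial roots [W2]. He showed in [W3] that the linearisation does not have closed range if the circle is fixed, and that his scheme for moving the circle is obstructed for every cone except possibly the Fubini–Study cone.

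To my knowledge, both the deformation theory in this remaining case and the existence of any example on a compact manifold with holonomy G₂ were open. We settle both.

### Results

On $\mathbb R\times\mathbb C^3$ use coordinates $(s,z)$, put $r=|z|$, and let
$$\varphi_0=ds\wedge\omega+\mathrm{Re}\,\Omega,\qquad \psi_0=\tfrac12\omega^2-ds\wedge\mathrm{Im}\,\Omega .$$
Let $E_0$ be the cokernel of $z:\mathcal O\to\mathcal O^3$ on $\mathbb C^3\setminus0$. It is the pullback of $T\mathbb P^2(-1)$. The quotient metric induces a connection $A_0$ on the $SO(3)$-bundle $\mathfrak{su}(E_0)$, called the *Fubini–Study cone*. It is an $s$-independent G₂-instanton, invariant under $SU(3)$ and dilations, with holonomy $SO(3)$. Its curvature $F_0$ has norm a positive multiple of $r^{-2}$. For $\ell>0$ and $\kappa\in SU(3)$, these data descend to
$$M=(\mathbb R\times\mathbb C^3)/\big((s,z)\sim(s+\ell,\kappa z)\big).$$

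**Definition.** An *FS-instanton* on $(Y,\psi)$ is an $SO(3)$ G₂-instanton $A$ on $Y\setminus\gamma$, where γ is a non-empty finite union of disjoint smooth circles, with the following property. Each circle has a neighbourhood smoothly identified with a tube $U=\{r<2R\}$ in some $M$, and the bundle is identified there with $\mathfrak{su}(E_0)$, so that:

- **(a)** at the points of $\gamma=\{r=0\}$, the form ψ is a positive multiple of $\psi_0$;
- **(b)** for some $\delta\in(0,\frac12]$ and all $j,k\ge0$, we have $|\nabla^k\partial_s^j(A-A_0)|\le C_{jk}\,r^{\delta-1-k}$.

Since $|F_A|\asymp r^{-2}$, the energy is finite and the singularity is not removable.

**Theorem A.** *There is a compact 7-manifold with a torsion-free G₂-structure of holonomy exactly G₂ that carries an FS-instanton singular along one circle. Every coclosed G₂-structure whose 4-form is sufficiently $C^3$-close to this one also carries such an instanton.*

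In particular, Tian's conjectural bound of codimension six cannot be improved for full holonomy, or for generic structures.

Fix an FS-instanton $A$ on $(Y,\psi_*)$. We call $(\psi,A')$ *near* $(\psi_*,A)$ if ψ is $C^\infty$-close to $\psi_*$ and there is a diffeomorphism Θ, $C^\infty$-close to the identity, such that $\Theta^*\psi$ satisfies (a) and $\Theta^*A'\cong A+a$ with $\sup(r^{1-\delta}|a|+r^{2-\delta}|\nabla a|)$ small. Here $r$ is extended positively outside the tubes.

**Theorem B.** *Let $Y$ be compact and connected, let $d\psi_*=0$, and let $A$ be an FS-instanton on $(Y,\psi_*)$. There are vector spaces $H,H'$ of the same finite dimension, a ball $\mathcal V\subset H$ about $0$, a $C^3$-neighbourhood $\mathcal U$ of $\psi_*$ among smooth closed 4-forms, and a continuous map*
$$\mathrm{ob}:\mathcal U\times\mathcal V\to H',$$
*smooth in the second variable, with the following properties.*

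1. *Each zero $(\psi,k)$ of* ob *determines an FS-instanton on $(Y,\psi)$. The point $(\psi_*,0)$ is a zero and gives $A$. For fixed ψ, distinct zeros give non-isomorphic instantons.*
2. *Every FS-instanton sufficiently near $(\psi_*,A)$ arises in this way.*

*In particular, if $H=0$, then $A$ persists uniquely under small coclosed perturbations.*

I do not prove that the instanton of Theorem A is a limit of smooth instantons.

### Method

Moving the singular set to cancel an infinite-dimensional cokernel is an idea of Takahashi [Ta] and Donaldson [D]. It was proposed for the present problem in [W3]. It often loses derivatives and requires Nash–Moser theory, as in [D, MP].

Here the obstructed modes satisfy the flat Dirac equation on $\mathbb R\times\mathbb R^2$, so Schauder theory gives a $C^{1,\delta}$ displacement of the curve. The next term of their expansion is as large as $A_0$ itself. However, it is exactly the term produced by rotating the frame along the curve inside G₂. Including this rotation makes the ordinary implicit function theorem applicable.

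For Theorem A we construct an equivariantly rigid reflexive sheaf on an abelian threefold and transplant its instanton to one of Joyce's resolutions.

## 2. The model operator

To simplify notation, assume γ is connected. A substitution $(s,z)\mapsto(f(s),f'(s)z)$ arranges that $\psi_*=\psi_0$ along γ.

### 2.1 Norms

Let $\rho>0$ be a smooth function on $Y\setminus\gamma$ equal to $r$ on $U$. For a small fixed $c$, let $W^k_\beta$ be the space with norm
$$\sup_x\ \rho(x)^{-\beta}\sum_{j\le k}\rho(x)^j\Big(\rho(x)^{-7}\int_{B(x,c\rho(x))}|\nabla^jf|^8\Big)^{1/8}.$$
Sobolev embedding and interior elliptic estimates hold uniformly on these rescaled balls. In particular, elements of $W^1_\beta$ are $O(\rho^\beta)$.

**Lemma 2.1.** *Let $L$ be an operator of order $m$ that is uniformly elliptic, with uniformly smooth coefficients, on the rescaled balls. Every $f\in W^0_{\beta-m}$ can be written $f=Lb_1+f_1$, where*
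$$\|b_1\|_{W^m_\beta}\le C\|f\|,\qquad |\nabla^kf_1|\le C_k\|f\|\rho^{\beta-m-k}\quad(k\ge0).$$
*Both terms are supported within distance $c\rho$ of the support of $f$.*

*Proof.* Take a partition of unity $\chi_i$ subordinate to sufficiently small balls of radius comparable to ρ, with bounded overlap. Solve $Lb^i=\chi_if$ on the doubled balls by freezing coefficients. Choose cutoffs $\chi_i'$ supported in the doubled balls and equal to 1 on a definite neighbourhood of $\operatorname{supp}\chi_i$. Put $b_1=\sum\chi_i'b^i$. Then $f_1=-\sum[L,\chi_i']b^i$, and $Lb^i=0$ near $\operatorname{supp}d\chi_i'$. Interior estimates give the bounds. ∎

### 2.2 Separation of variables

On pairs $b=(\xi,a)$ consisting of an adjoint-valued function and 1-form, put
$$L_Ab=\big(d_A^*a,\ d_A\xi+*(d_Aa\wedge\psi_*)\big).$$
For a torsion-free structure this is the twisted Dirac operator $\sum c_i\nabla_i$, and
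$$L_A^2=\nabla^*\nabla+\sum_{i<j}c_ic_jF_{ij}.\tag{1}$$

Let $L_0$ be this operator for $(\psi_0,A_0)$. By radial parallel transport, regard sections as functions of $(s,r)$ with values in the space $\mathcal H$ of $L^2$ sections over $S^5$. Then
$$L_0(r^{-2}u)=r^{-2}Du,\qquad D=I\partial_s+K(\partial_r-Q/r).$$
Here $I$ and $K$ are Clifford multiplication by $ds$ and $dr$, and $Q$ is self-adjoint and elliptic on $S^5$. It equals $P+1$ in the notation of [W2]. The relations are
$$I^2=K^2=-1,\quad IK=-KI,\quad IQ=QI,\quad QK=-K(Q+1);$$
see [W2] or [GW, §6]. They give
$$D^2=-\Delta_3+Q^2/r^2,\qquad \Delta_3=\partial_s^2+\partial_r^2+r^{-1}\partial_r.\tag{2}$$

We use the following results of Wang ([W2, Theorem 1.8 and Corollary 1.11], [W3, Proposition 4.1]).

- The eigenvalues of $Q$ other than $0$ and $-1$ have modulus at least $\nu=2\sqrt2-1>\frac32$.
- The map $e:\mathbb C^3\to\ker Q$ given by $e(w)=r^2\iota_wF_0$ is an isomorphism.
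- The lowest eigenvalue of $\nabla^*\nabla$ on $\mathfrak{su}(E_0)|_{S^5}$ is 4.

### 2.3 Moving the curve

If $A$ is an instanton for $\psi_0$ and $X$ is any vector field, then
$$L_A(0,\iota_XF_A)=\Big(-\sum\partial_jX_i\,F_{ij},\ -*(F_A\wedge\mathrm{Lie}_X\psi_0)\Big).\tag{3}$$
The first component follows from $d_A^*F_A=0$. The second follows from the Bianchi identity and the covariant Lie derivative of $F_A\wedge\psi_0=0$. We abbreviate $(0,\iota_XF)$ to $\iota_XF$.

Write $\mathfrak g_2=\mathfrak{su}(3)\oplus\mathfrak m$ orthogonally. For $w\in\mathbb C^3$ there is a unique $m_w\in\mathfrak m$ with $m_w\partial_s=w$. The 2-form part of $F_0$ lies in $\mathfrak{su}(3)$. Hence, for $A=A_0$, the right side of (3) vanishes wherever $\nabla X\in\mathfrak m$.

Fix an even mollifier η, and for a function $h(s)$ put $h_r(s)=\int\eta(\tau)h(s-r\tau)\,d\tau$. Regard this as a function of $(s,z)$. The usual mollifier estimates give the following.

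- The map $h\mapsto h_r$ is bounded on $C^{1,\delta}$, and $h_r=h+O(r^{1+\delta})$ for $h\in C^{1,\delta}$.
- The map $h\mapsto h_rz$ is bounded from $C^\delta$ to $C^{1,\delta}$.
- If $h$ is smooth, then $h_r$ is smooth in $(s,z)$, because it is even in $r$.

Fix a cutoff $\chi(r)$ equal to 1 near 0 and supported in $r\le R$. For a normal vector field $v$ along γ, that is, a function with $v(s+\ell)=\kappa v(s)$, define
$$X_v=\chi\cdot\big(v_r+(m_{v'})_r\,z\big),\qquad J_0v=L_0(\iota_{X_v}F_0).$$
The map $v\mapsto X_v$ is bounded on $C^1$ and on $C^{1,\delta}$. Along γ we have $X_v=v$ and $\nabla X_v=m_{v'}$. So (3) gives
$$|J_0v|\le Cr^{\delta-2}\|v\|_{C^{1,\delta}}.$$

**Proposition 2.2.** *Let $f\in W^0_{\delta-2}$ on $M$ be supported in $r\le2R$. There is a unique solution $B=\mathcal Gf$ of $L_0B=f$ that is $O(r^{-2})$ as $r\to0$ and $O(r^{-3})$ as $r\to\infty$. It has the form*
$$B=b-\iota_{X_v}F_0,\qquad \|v\|_{C^{1,\delta}}+\|b\|_{W^1_{\delta-1}(U)}\le C\|f\|.$$
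*Moreover, $\mathcal G$ is symmetric for the $L^2$ pairing.*

*Proof.* **Uniqueness.** If $Du=0$, then (2) shows that $\|u\|_{\mathcal H}^2$ is subharmonic on $S^1\times(\mathbb R^2\setminus0)$. If it is bounded and tends to zero at infinity, it vanishes. To see this, apply the maximum principle to $\|u\|^2+\varepsilon\log r$ on $r\le r_1$, let $\varepsilon\to0$, and then let $r_1\to\infty$.

For existence, normalise $\|f\|=1$. By Lemma 2.1 we may assume that $g=r^2f$ is supported in $r\le3R$ and satisfies $|\nabla^kg|\le C_kr^{\delta-k}$. The operator $D$ preserves the space of *low modes* $\ker Q\oplus K\ker Q$ and its orthogonal complement, the *high modes*. We solve $Du=g$ on each.

**High modes.** Solve $D^2u=Dg$ on $\{\varepsilon\le r\le\varepsilon^{-1}\}$ with zero boundary values. By (2) this Dirichlet problem is uniquely solvable, and the solution takes values in the high modes. Where $u\ne0$,
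$$(-\Delta_3+\nu^2r^{-2})\|u\|\le\|Dg\|\le Cr^{\delta-1}\mathbf 1_{r\le3R}.$$
We have $(-\Delta_3+\nu^2r^{-2})r^\beta=(\nu^2-\beta^2)r^{\beta-2}$. Comparison with $\beta=1+\delta$ and $\beta=-1$ gives
$$\|u\|\le C\min(r^{1+\delta},r^{-1}).$$
Let $\varepsilon\to0$ along a subsequence. Interior estimates on the cover $\mathbb R\times\mathbb C^3$ give the corresponding pointwise and derivative bounds. The uniqueness argument applied to $Du-g$ shows that $Du=g$.

**Low modes.** Write $u=u_0+Ku_1$ and $g=g_0+Kg_1$, with $u_i,g_i$ valued in $\ker Q$. The equation becomes
$$I\partial_su_0-(\partial_r+r^{-1})u_1=g_0,\qquad \partial_ru_0-I\partial_su_1=g_1.$$
Introduce an auxiliary plane with $x+iy=re^{i\vartheta}$. For $\mathbf u=(u_0,e^{I\vartheta}u_1)$ and $\mathbf g=(g_0,e^{I\vartheta}g_1)$, the system is the flat Dirac equation on $\mathbb R^3$:
$$\begin{pmatrix}I\partial_s&-\partial_x+I\partial_y\\ \partial_x+I\partial_y&-I\partial_s\end{pmatrix}\mathbf u=\mathbf g.$$
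The function $\mathbf g$ is bounded in $C^\delta$, vanishes on the axis, and is supported in a cylinder. Convolve it with the fundamental solution, which is homogeneous of degree $-2$. The result is $O(1/r)$ at infinity and is bounded in $C^{1,\delta}$ by Schauder theory. It inherits equivariance under deck transformations and rotations, so it has the required form.

Rotational symmetry gives
$$u_0=u_0(s,0)+O(r^{1+\delta}),\qquad u_1=r\,q(s)+O(r^{1+\delta}).$$
The first equation on the axis gives $2q=I\partial_su_0(s,0)$. Define $v\in C^{1,\delta}$ by $e(v)=-u_0(\cdot,0)$. Then
$$u=-e(v)-\tfrac r2KIe(v')+O(r^{1+\delta}).\tag{4}$$

**Identification of the expansion.** For constant $w$, the linear vector field $sw+m_wz$ has derivative in $\mathfrak m$. By (3), the function $se(w)+r^2\iota_{m_wz}F_0$ lies in $\ker D$. The low-mode equations show that $se(w)+\frac r2KIe(w)$ does too. The difference is independent of $s$ and homogeneous of degree one. It vanishes because 1 is not an eigenvalue of $Q$. Thus
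$$r^2\iota_{m_wz}F_0=\tfrac r2KIe(w).$$

Since $X_v=v+m_{v'}z+O(r^{1+\delta})$, equation (4) and the high-mode bound show that $b=B+\iota_{X_v}F_0$ is $O(r^{\delta-1})$. Interior estimates for $L_0b=f+J_0v$ give its $W^1_{\delta-1}$ bound.

Symmetry follows from Green's formula. The boundary terms are $O(r)$ at zero and $O(r^{-1})$ at infinity. ∎

The field $v$ is determined by $\lim_{r\to0}r^2B=-e(v)$. Uniqueness therefore gives, for all $v\in C^{1,\delta}$ and all $b\in W^1_{\delta-1}$ supported in $U$,
$$\|v\|_{C^{1,\delta}}+\|b\|_{W^1_{\delta-1}}\le C\|L_0b-J_0v\|_{W^0_{\delta-2}}.\tag{5}$$

## 3. Deformation theory

In §§3.1–3.3 we assume only that $Y$ is compact and connected, that $\psi_*=\psi_0$ along γ, and that $A$ satisfies (b). We do not require $\psi_*$ to be closed or $A$ to be an instanton. Put
$$\mathcal X=C^{1,\delta}\oplus W^1_{\delta-1},\qquad\mathcal Y=W^0_{\delta-2},$$
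and write elements of $\mathcal X$ as $y=(v,b)=(v,\xi,a)$.

### 3.1 The nonlinear map

For $(w,\Psi)\in\mathbb C^3\times\Lambda^4$ near $(0,\psi_0)$, there is a smooth $SU(3)$-equivariant choice of $T(w,\Psi)\in GL(7)$ such that
$$T\partial_s=\partial_s+w,\qquad T^*\Psi\in\mathbb R_+\psi_0,\qquad T(w,\psi_0)=1+m_w+O(|w|^2).$$
Indeed, the orbit of $\psi_0$ is open, so there is a unique $N\in\exp(\mathfrak g_2^\perp)$ near 1 with $N^*\Psi=\psi_0$. Put $T=N\lambda\exp(m_{w_1})$. The inverse function theorem determines $(\lambda,w_1)$ near $(1,0)$ from the first condition.

For small $v$ and ψ close to $\psi_*$, define
$$T_v(s)=T\big(v'(s),\psi(s,v(s))\big),\qquad \Phi=\Phi_{v,\psi}=\mathrm{id}+\chi\cdot\big(v_r+(T_v-1)_r\,z\big).$$
This is a $C^{1,\delta}$ diffeomorphism of $Y$. It is smooth off γ, and smooth everywhere if $v$ is smooth. It carries γ to the graph of $v$, with derivative $T_v$ along γ. So $\Phi^*\psi$ is of class $C^\delta$ and is a multiple of $\psi_0$ along γ. Consequently
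$$|F_0\wedge\Phi^*\psi|\le Cr^{\delta-2}\|\Phi^*\psi\|_{C^\delta}.$$

Put $Gv=-\sum\partial_j(X_v)_i(F_A)_{ij}$ in the coordinates of $U$. Define
$$\mathcal F(y;\psi)=\big(d_A^*a-Gv,\ \ d_{A+a}\xi+*(F_{A+a}\wedge\Phi^*\psi)\big)\in\mathcal Y,$$
where $*$ and $d_A^*$ use the fixed metric of $\psi_*$.

Hölder spaces are algebras, and composition with a smooth function acts smoothly on them. Hence $v\mapsto\Phi^*\psi\in C^\delta$ is smooth. The map $\mathcal F$ is a bounded polynomial expression in $(y,\Phi^*\psi)$. So it is smooth in $y$, and jointly smooth along smooth families of forms ψ.

Set $[\psi]=\|\psi-\psi_*\|_{C^0(Y)}+\|\psi-\psi_*\|_{C^3(U)}$. The map $\mathcal F$ is continuous in ψ for this norm. With $\mathcal L=D_y\mathcal F(0;\psi_*)$, we have, for small $y$ and $[\psi]$,
$$\|\mathcal F(0;\psi)-\mathcal F(0;\psi_*)\|\le C[\psi],\qquad\|D_y\mathcal F(y;\psi)-\mathcal L\|\le C(\|y\|+[\psi]).\tag{6}$$

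The linearisation is
$$\mathcal Ly=L_Ab-Jv,\qquad Jv=\big(Gv,\ -*(F_A\wedge\mathrm{Lie}_{\dot\Phi}\psi_*)\big).$$
Here $\dot\Phi=X_v+\chi(\Sigma v)_rz$, where $\Sigma(s)$ is a smooth tensor that vanishes if $\psi_*=\psi_0$ on $U$. We claim that
$$\|(J-J_0)v\|_{\mathcal Y}\le C\|v\|_{C^1}.\tag{7}$$
To see this, consider
$$\mathrm{Lie}_{\dot\Phi}\psi_*-\mathrm{Lie}_{X_v}\psi_0=\mathrm{Lie}_{X_v}(\psi_*-\psi_0)+\mathrm{Lie}_{\chi(\Sigma v)_rz}\psi_*.$$
The left side is a multiple of $\psi_0$ along γ. The right side differs from its value on γ by at most $Cr^\delta\|v\|_{C^1}$. So its wedge product with $F_0$ obeys (7). The remaining terms of $J-J_0$ contain a factor $F_A-F_0=O(r^{\delta-2})$ or $*-*_0=O(r)$, and at most one derivative of $X_v$ or $\dot\Phi$. They obey (7) as well.

### 3.2 The index

**Proposition 3.1.** *The operator $\mathcal L:\mathcal X\to\mathcal Y$ is Fredholm of index zero.*

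*Proof.* Let $\chi_\varepsilon$ be a cutoff supported in $r<\varepsilon$ and equal to 1 for $r\le\varepsilon/2$. Then
$$L_0(\chi_\varepsilon b)-J_0v=\chi_\varepsilon\mathcal Ly+[L_A,\chi_\varepsilon]b+(L_0-L_A)(\chi_\varepsilon b)+\chi_\varepsilon(J-J_0)v-(1-\chi_\varepsilon)J_0v.$$
The third term has norm at most $C\varepsilon^\delta\|\chi_\varepsilon b\|$. For small fixed ε, (5) and (7) give
$$\|v\|_{C^{1,\delta}}+\|\chi_\varepsilon b\|\le C\Big(\|\mathcal Ly\|+\|v\|_{C^1}+\sup_{\operatorname{supp}d\chi_\varepsilon}|b|\Big).\tag{8}$$
Together with interior estimates, this gives a compact set $Y'\subset Y\setminus\gamma$ with
$$\|y\|\le C\big(\|\mathcal Ly\|+\|v\|_{C^1}+\sup\nolimits_{Y'}|b|\big).\tag{9}$$
The last two seminorms are compact. Hence $\mathcal L$ has closed range and finite-dimensional kernel.

Interpolate the G₂-structure and the connection to the model on a thin tube, and symmetrise the resulting operator. This gives a formally self-adjoint operator $L'$ that equals $L_0$ near γ and has symbol close to that of $L_A$. Put
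$$\mathcal L'y=L'(b-\iota_{X_v}F_0).$$
Estimate (9) holds along the segment from $\mathcal L$ to $\mathcal L'$, so the two operators have the same index.

Identify $\mathcal X$ with the space of sections $b-\iota_{X_v}F_0$. These are $O(r^{-2})$, so Green's formula for $L'$ has no boundary term on $\mathcal X$. Thus the $L^2$ pairing injects $\ker\mathcal L'$ into the annihilator of the range.

Conversely, let $\mu\in\mathcal Y^*$ annihilate the range. On sections compactly supported in $Y\setminus\gamma$, it is the pairing with a smooth section $B$ satisfying $L'B=0$. Choose ε so that $L'=L_0$ on $r<\varepsilon$. If $f\in\mathcal Y$ is supported in $r\le\varepsilon/2$, then $\chi_\varepsilon\mathcal Gf\in\mathcal X$ and
$$L'(\chi_\varepsilon\mathcal Gf)=f+c(d\chi_\varepsilon)\mathcal Gf,$$
where $c$ is Clifford multiplication. Therefore
$$\mu(f)=-\langle B,c(d\chi_\varepsilon)\mathcal Gf\rangle=\langle\mathcal G(c(d\chi_\varepsilon)B),f\rangle.$$
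So $B=\mathcal G(c(d\chi_\varepsilon)B)$ near γ. It follows that $B\in\ker\mathcal L'$ and that μ is the pairing with $B$ on all of $\mathcal Y$. The index is zero. ∎

### 3.3 Zeros of $\mathcal F$ are FS-instantons

Let $H=\ker\mathcal L$, and let Π be a projection onto the range of $\mathcal L$. Choose $\lambda:\mathcal X\to H$ that restricts to the identity on $H$ and is given by pairings with smooth compactly supported test sections. Then $\mathcal L^\sharp=(\mathcal L,\lambda):\mathcal X\to\Pi\mathcal Y\oplus H$ is invertible. Put $\mathcal F^\sharp=(\Pi\mathcal F,\lambda)$.

By (6), there is $\varepsilon_0>0$ such that
$$\|(\mathcal L^\sharp)^{-1}D_y\mathcal F^\sharp-1\|\le\tfrac14\qquad\text{when }\|y\|,[\psi]\le\varepsilon_0.\tag{10}$$

**Lemma 3.2.** *There is a constant $C_1$, depending only on the data on $U$, with the following property. Suppose that ψ is smooth and closed, $[\psi]\le\varepsilon_0$, $\|y\|<\varepsilon_0/C_1$ and $\mathcal F(y;\psi)=0$. Then $\xi=0$, $v$ is smooth, and $\Phi_*(A+a)$ is an FS-instanton on $(Y,\psi)$.*

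*Proof.* Elliptic regularity shows that $b$ is smooth off γ. Since $\Phi^*\psi$ is closed, the Bianchi identity gives $d_{A+a}^*d_{A+a}\xi=0$. Thus
$$\int(1-\chi_\varepsilon)^2|d_{A+a}\xi|^2\le4\int|d\chi_\varepsilon|^2|\xi|^2\to0.$$
So ξ is parallel. Its radial limit at γ is $A_0$-parallel on $S^5$, hence zero. Therefore $\xi=0$ and $F_{A+a}\wedge\Phi^*\psi=0$.

For regularity along γ we use the parameter trick [An]. Let $\tau_h$ be the flow of a multiple of $\partial_s$ that is supported in $U$ and equals $\partial_s$ for $r\le R$. Lift it to the bundle by the model identification. Then $y_h=\tau_h^*y$ is a zero of the map $\mathcal F_h$ built from the pullbacks of $A$, ψ and the metric. Let $C_1$ bound the norms of $\tau_h^*$ on $\mathcal X$ for small $h$.

By (b), the map $h\mapsto\tau_h^*A-A\in W^1_{\delta-1}$ is smooth. So $\mathcal F_h$ depends smoothly on $h$. For small $h$, (10) shows that $(\Pi\mathcal F_h,\lambda)$ is injective, with invertible derivative, on the $\varepsilon_0$-ball. The function $\lambda(y_h)$ is smooth in $h$, because derivatives can be moved onto the test sections. The implicit function theorem now shows that $h\mapsto y_h\in\mathcal X$ is smooth.

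Hence $v$ and Φ are smooth, and $\partial_s^ja\in W^1_{\delta-1}$ near γ for every $j$. Differentiate the equation $j$ times in $s$ and apply the scaled interior estimates, inductively in $j$. This gives (b) for $A+a$. The chart Φ satisfies (a) by construction. ∎

### 3.4 Proof of Theorem B

**Lemma 3.3.** *The operator $d_A^*d_A:W^2_\delta\to W^0_{\delta-2}$ is an isomorphism.*

*Proof.* For the model, the eigenvalue bound in §2.2 gives
$$(-\partial_s^2-\partial_r^2-5r^{-1}\partial_r+4r^{-2})\|\zeta\|_{L^2(S^5)}\le\|d_{A_0}^*d_{A_0}\zeta\|_{L^2(S^5)}.$$
Since $\delta(\delta+4)<4$, the function $r^\delta$ is a strict supersolution. Lemma 2.1 and the maximum principle give the analogue of (5).

As in Proposition 3.1, the operator is therefore semi-Fredholm. Its index equals that of the Laplacian $\Delta'$ of a metric and connection that agree with the model near γ. Both operators are injective, because a kernel element is parallel and tends to zero at γ.

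It remains to show that $\Delta'$ is onto. Smooth the right side by Lemma 2.1 and solve the Dirichlet problems on $Y\setminus\{r<\varepsilon\}$. The eigenvalue bound near γ and the Poincaré inequality elsewhere give $\int\rho^{-2}|\zeta|^2\le C\int|\nabla\zeta|^2$. This bounds the solutions on compact sets. The supersolution then bounds them by $Cr^\delta$ in $L^2(S^5)$ near γ. A subsequence converges to a solution in $W^2_\delta$. ∎

Now let $A$ be as in Theorem B, so that $\mathcal F(0;\psi_*)=0$. By (10), the equation $\mathcal F^\sharp(y;\psi)=(0,k)$ has a unique small solution $y(\psi,k)$. Set
$$H'=\ker\Pi,\qquad \mathrm{ob}(\psi,k)=\mathcal F(y(\psi,k);\psi).$$
Proposition 3.1 gives $\dim H=\dim H'$. By Lemma 3.2, zeros of ob give FS-instantons.

Lemma 3.3 and the implicit function theorem give the following gauge fixing. For small $(v,a)$ there is a unique small $\zeta\in W^2_\delta$ such that
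$$d_A^*\big((\exp\zeta)^*(A+a)-A\big)=Gv.\tag{11}$$

**Distinct zeros give distinct instantons.** Suppose two zeros for the same ψ give isomorphic instantons. Their singular sets agree, so they have the same $v$. Thus $g^*(A+a)=A+a'$ for a gauge transformation $g$, and $\nabla_Ag$ is small in $W^1_{\delta-1}$. The radial limit of $g$ is an $A_0$-parallel automorphism over $S^5$, so it is the identity. Integrating $\nabla_Ag$ gives $g=\exp\zeta$ with ζ small in $W^2_\delta$. Uniqueness in (11) gives $g=1$.

**Every nearby instanton occurs.** Let $(\psi,A')$ be near $(\psi_*,A)$ via Θ. Then $\Theta(\gamma)$ is the graph of a $C^\infty$-small $v$. The diffeomorphism $\Theta'=\Theta^{-1}\Phi_{v,\psi}$ is $C^\infty$-close to the identity and preserves γ. Along γ its derivative preserves the line $\mathbb R\partial_s$ and preserves $\psi_0$ up to scale. So its $z$-component is $p(s)z+O(r^2)$ with $p(s)\in\mathbb R_+\cdot SU(3)$.

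Near γ, lift $\Theta'$ to the bundle by $p(s)$, followed by parallel transport along the remaining segments of length $O(r^2)$. Away from γ use parallel transport, and interpolate. Then $\Theta'^*A_0-A_0$ is small in $W^1_0(U)$. Using (b), we get $\Phi_{v,\psi}^*A'\cong A+a'$ with $a'$ small in $W^1_{\delta-1}$. After the gauge fixing (11), the point $(v,0,a')$ is a small zero of $\mathcal F$. ∎

## 4. A rigid singular instanton on a flat orbifold

### 4.1 The orbifold

Let
$$C_1=C_2=\mathbb C/\mathbb Z[i],\qquad C_3=\mathbb C/(1+i)\mathbb Z[i],\qquad\mathbb T=C_1\times C_2\times C_3.$$
On $T^7=(\mathbb R/\mathbb Z)\times\mathbb T$ define
$$\alpha(s,z)=(s+\tfrac18,\kappa z),\qquad\kappa z=(iz_2,z_1,iz_3),$$
$$\sigma(s,z)=(-s,\bar z_2,\bar z_1,1-\bar z_3).$$
Both maps preserve $\varphi_0$. They satisfy $\alpha^8=\sigma^2=1$ and $\sigma\alpha\sigma=\alpha^{-1}$, and generate a dihedral group Γ of order 16. Put $Y_0=T^7/\Gamma$. This is a variant of the dihedral orbifolds in [J1].

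Non-trivial powers of α translate $s$, so they have no fixed points. The elements $\alpha^{2k+1}\sigma$ are conjugate to $\alpha\sigma$. A fixed point of $\alpha\sigma$, with $z_3=x+iy$, would satisfy $x+y-\frac{1+i}2\in\mathbb Z[i]$, which is impossible.

The remaining four non-trivial elements are conjugate to σ. Its fixed set is the pair of 3-tori
$$\{s\in\{0,\tfrac12\},\ z_2=\bar z_1,\ \mathrm{Re}\,z_3\in\tfrac12+\mathbb Z\}.$$
The resulting eight tori lie over distinct values of $s$, and α permutes them transitively. So the singular set $S$ of $Y_0$ is one 3-torus, with neighbourhood $T^3\times B^4/\pm1$.

The group $\pi_1(Y_0)$ is finite. By [Ar], it is the quotient of the lifted crystallographic group by the normal subgroup generated by elements with fixed points. That subgroup contains the translation by $(1-n)\lambda$ for each of its linear parts $n$ and each lattice vector λ. Its linear parts include $d\sigma$ and $\kappa^2=\mathrm{diag}(i,i,-1)$, which have no common non-zero fixed vector in $\mathbb R^7$. So these translations span $\mathbb R^7$, and the subgroup has finite index.

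### 4.2 The sheaf

On $\mathbb T$ consider the divisors
$$D_1=\{z_1=0\},\qquad D_2=\{z_2=0\},\qquad D_3=\{z_3=0\}+\{z_3=1\}.$$
Let $L_j=\mathcal O(D_j)$, with canonical section $\theta_j$. Define $E$ by
$$0\to\mathcal O\xrightarrow{\ \theta=(\theta_1,\theta_2,\theta_3)\ }V=L_1\oplus L_2\oplus L_3\xrightarrow{\ \pi\ }E\to0.$$
It is reflexive of rank two. It is singular exactly at $Z=\{(0,0,0),(0,0,1)\}$, and is isomorphic to $E_0$ on a punctured neighbourhood of each of these points.

Both κ and σ exchange $D_1$ with $D_2$ and preserve $D_3$. So they act on $V$, fixing θ, and hence on $E$. The action of σ is antilinear.

The map κ fixes both points of $Z$. In the local frames in which θ is the centred coordinate vector, κ acts on $E_0$ in the standard way. The map σ exchanges the two points. So $(S^1\times Z)/\Gamma$ is a single circle γ, disjoint from $S$. It has a flat tubular neighbourhood in the model $M$ with $\ell=\frac18$ and monodromy κ.

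**Lemma 4.1.** *The sheaf $E$ is slope stable for the flat metric.*

*Proof.* Represent the Chern class of a line bundle $N$ by a constant Hermitian matrix $h_N$. Each $L_j$ has degree on $C_j$ equal to the area of $C_j$. So we may normalise so that $h_{L_j}$ is the $j$-th diagonal matrix unit and $\deg N=\operatorname{tr}h_N$. Then $E$ has slope $\frac32$.

A non-zero map $E\to N$ is given by sections $f_j$ of $N\otimes L_j^{-1}$ with $\sum f_j\theta_j=0$. At least two of them are non-zero. Effective divisors on a torus have semipositive classes, so $h_N\ge h_{L_j}$ for two values of $j$. Hence $\deg N\ge2>\frac32$. Apply this to the double dual of any rank-one torsion-free quotient of $E$. ∎

The groups $\mathrm{Ext}^*(E,E)$ are the hypercohomology of the complex
$$\mathcal C:\quad V^*\to\mathcal O\oplus\mathrm{End}\,V\to V$$
in degrees $-1,0,1$. Its maps are $\eta\mapsto(\eta\theta,\theta\eta)$ and $(f,h)\mapsto h\theta-\theta f$.

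**Lemma 4.2.** *The κ-invariant part of $\mathbb H^1(\mathcal C)$ is zero.*

*Proof.* Put $P_j=H^0(C_j,L_j)$ and $P_j'=H^1(C_j,L_j^{-1})$. For $\{j,k,l\}=\{1,2,3\}$, the Künneth formula gives
$$H^1(L_j^{-1})=P_j',\qquad H^2(L_j^{-1})=P_j'\otimes\langle d\bar z_k,d\bar z_l\rangle,$$
$$H^1(L_j^{-1}L_k)=P_j'\otimes P_k,\qquad H^2(L_j^{-1}L_k)=P_j'\otimes P_k\otimes d\bar z_l.$$
We examine the three terms of total degree one in the hypercohomology spectral sequence.

*The term $H^2(V^*)$.* It injects into $H^2(\mathrm{End}\,V)$, because multiplication by $\theta_k$ detects the $d\bar z_l$ component of a class in $H^2(L_j^{-1})$.

*The term $H^0(V)$.* Each $\theta_j$ is in the image of $H^0(\mathrm{End}\,V)$. The remaining space $P_3/\mathbb C\theta_3$ embeds in $T_0C_3\oplus T_1C_3$, where $\kappa^2$ acts by $-1$.

*The term $H^1(\mathcal O\oplus\mathrm{End}\,V)$.* The map $\kappa^2$ has no invariants in $H^1(\mathcal O)$. Its eigenvalues are $\pm i$ on $P_1'$ and $P_2'$, and $\pm1$ on every $P_k$. So invariants can occur only in $P_3'\otimes\langle\theta_1,\theta_2\rangle$. There is an exact sequence
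$$0\to P''\to P_3'\xrightarrow{\theta_3}H^1(C_3,\mathcal O)\to0,$$
where $P''$ is the space of functions on $\{0,1\}$ modulo constants. Here κ acts trivially on $P''$, and $\kappa^2$ acts by $-1$ on the quotient. Since κ exchanges $\theta_1$ and $\theta_2$, the invariants are $P''\otimes(\theta_1+\theta_2)$. This is the image of $P''\subset H^1(V^*)$.

No invariant class of total degree one survives to the second page. ∎

### 4.3 The instanton and its rigidity

By [BS], a stable reflexive sheaf has a finite-energy Hermitian–Einstein metric, unique up to scale. Our metric is therefore Γ-invariant. The induced connection $A$ on $\mathfrak g=\mathfrak{su}(E)$ is a Γ-invariant G₂-instanton on $S^1\times(\mathbb T\setminus Z)$.

Near $Z$, the sheaf $E$ is the pullback of a stable bundle on $\mathbb P^2$. In this situation [JSW, Theorem 2.5] states that the metric is conformal to the model metric times $e^\varsigma$, where ς is bounded and
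$$|\nabla^k\varsigma|\le C_kr^{\delta-k}\qquad(k\ge1)$$
for some $\delta>0$. We take $\delta\le\frac12$. The isometry $e^{\varsigma/2}$ is canonical, hence κ-equivariant. So $A$ satisfies (b) along $\gamma\subset Y_0$, and the operator $\mathcal L$ is defined on $Y_0\setminus(\gamma\cup S)$.

**Proposition 4.3.** *Suppose $\mathcal L(v,b)=0$ on $Y_0\setminus(\gamma\cup S)$, where $v\in C^{1,\delta}$, $b\in W^1_{\delta-1}$ near γ, and $|b|\le C/\mathrm{dist}(\cdot,S)$ near $S$. Then $(v,b)=0$.*

*Proof.* Lift to $T^7$. The fixed tori have codimension four, so the bound on $b$ makes the equation hold across them in the sense of distributions. Thus $b$ is smooth there. By (3), the section $B=b-\iota_{X_v}F_A$ satisfies $L_AB=0$, and it is $O(r^{-2})$.

Write $L_A=I\partial_s+L_6$, where $L_6$ is formally self-adjoint and anticommutes with $I$. The Fourier coefficients of $B$ in $s$ satisfy
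$$L_6B_k=-2\pi ik\,IB_k,\qquad L_6^2B_k=-(2\pi k)^2B_k.$$
Both $B_k$ and $L_6B_k$ are $O(r^{-2})$, so integration by parts has no boundary term. It gives $B_k=0$ for $k\ne0$.

Thus $B$ is independent of $s$, and so is $e(v)=-\lim r^2B$. Invariance under α gives $\kappa v=v$, so $v=0$. Hence $B=(\xi,a)$ is $O(r^{\delta-1})$ and κ-invariant.

For an instanton, the curvature term in (1) has zero function component, and its 1-form components are a fixed multiple of $\sum_j[F_{ij},a_j]$. Since $\iota_{\partial_s}F_A=0$, both ξ and $a(\partial_s)$ are harmonic. They vanish by the argument in Lemma 3.2. The remaining equations and the Kähler identities show that $\beta=a^{0,1}$ satisfies
$$\bar\partial\beta=0,\qquad\bar\partial^*\beta=0\qquad\text{on }\mathbb T\setminus Z.$$

Choose a smooth κ-invariant metric on $V$, and let $\jmath:E\to V$ be the orthogonal splitting off $Z$. Since ς is bounded, the quotient metric and the Hermitian–Einstein metric give uniformly equivalent norms on $\mathrm{End}\,E$.

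Put $\tilde\beta=\jmath\beta\pi$. Since $\pi\bar\partial\tilde\beta=0$, we have $\bar\partial\tilde\beta=\theta\eta$ for a $V^*$-valued $(0,2)$-form η. From $|\bar\partial\jmath|\le C/r$ and $|\theta|\asymp r$, we get $\eta=O(r^{\delta-3})$. So $\eta\in L^2$. The identities
$$\bar\partial\tilde\beta=\theta\eta,\qquad\bar\partial\eta=0,\qquad\tilde\beta\theta=0,\qquad\eta\theta=0$$
extend across $Z$ as distributions, because the forms are $o(r^{-5})$.

Thus, up to a sign on η, the pair $(\eta,\tilde\beta)$ is an invariant $L^2$ cocycle of degree one in the Dolbeault resolution of $\mathcal C$. This resolution is an elliptic complex with smooth coefficients. By Lemma 4.2 and Hodge theory, the cocycle has an $L^2$ primitive.

The $\mathrm{End}\,V$ component $\tilde h$ of the primitive maps θ to a multiple of θ and satisfies $\pi\bar\partial\tilde h=\pi\tilde\beta$. So it induces $h\in L^2(\mathrm{End}\,E)$ with $\bar\partial h=\beta$. Since $\bar\partial^*\beta=0$,
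$$\int(1-\chi_\varepsilon)|\beta|^2\le C\|h\|_{L^2}\big\||d\chi_\varepsilon|\,\beta\big\|_{L^2}\le C\varepsilon^{1+\delta}\to0.$$
Therefore $\beta=0$, and so $a=0$. ∎

Finally we record the isotropy along $S$. On a fixed torus of σ, the section $\theta_3$ has no zeros. So $E\cong L_1\oplus L_2$ there, with σ exchanging the summands antilinearly. The real subbundle $E_{\mathbb R}$ is isomorphic to $L_1$, hence orientable. Consequently
$$\mathfrak g|_{T^3}=\mathfrak{so}(E_{\mathbb R})\oplus i\,\mathrm{Sym}_0(E_{\mathbb R})=\mathbb R\oplus N,\tag{12}$$
where $N$ is a Hermitian line bundle and σ acts by $1\oplus(-1)$. The restriction $A_S$ of $A$ to the torus preserves this splitting.

## 5. Proof of Theorem A

### 5.1 Joyce's resolution

Let $X_t$ be the Eguchi–Hanson space of scale $t$, with its standard radial coordinate $\rho\ge t$. The Laplacian on radial functions is
$$\Delta=\rho^{-3}\partial_\rho\,\rho^3(1-t^4\rho^{-4})\,\partial_\rho.$$
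Replace a small neighbourhood of $S$ by the corresponding part of $T^3\times X_t$. This gives a compact smooth manifold $Y_t$. We use the following results of Joyce [J1], in the form given in [Wal, §4].

- There is a G₂-structure $\tilde\varphi_t$ on $Y_t$ that equals the product structure on a fixed region $\{\rho\le\rho_0\}$ and equals $\varphi_0$ outside the replaced neighbourhood. For $\rho\ge2t$ it satisfies $|\nabla^k(\tilde\varphi_t-\varphi_0)|\le C_kt^4\rho^{-4-k}$.
- For small $t$ there is a torsion-free $\varphi_t$ with $|\varphi_t-\tilde\varphi_t|\le Ct^{1/2}$. By [Wal, §4], the same bound holds in a Hölder norm on compact sets away from $S$.

The group $\pi_1(Y_t)=\pi_1(Y_0)$ is finite, so $\varphi_t$ has holonomy exactly G₂ [J2, Proposition 10.2.2].

We may assume that $\varphi_t\to\varphi_0$ smoothly on the tube $U$ around γ. To arrange this, solve the Dirichlet problem for equivariant harmonic coordinates on a slightly larger flat tube. By Schauder theory, these coordinates converge to the flat ones in a Hölder norm with one derivative. In them the metrics are Ricci-flat and converge in a Hölder norm, so they converge smoothly in the interior by ellipticity [DK]. The parallel forms $\varphi_t$ then converge smoothly too. Cutting off gives diffeomorphisms that tend to the identity in $C^1$, and we pull back by these.

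Take $\psi_*=*\tilde\varphi_t$ as the reference form on $Y_t$, and put $\psi_t=*\varphi_t$. We have shown that
$$[\psi_t]\to0\qquad\text{as }t\to0.\tag{13}$$

### 5.2 The approximate instanton

Near $S$ we follow the gluing scheme of [Wal]. The space $X_t$ carries a Hermitian line bundle $\mathcal R$ of degree one on its exceptional sphere, which has area $\pi t^2$. It has an anti-self-dual connection $B_t$ whose curvature, in the standard orthonormal coframe, is
$$\pm2i\,t^2\rho^{-4}(e^{12}-e^{03}).$$
For $\rho\ge2t$, this connection differs from the flat connection with holonomy $-1$ by a form $b_t$ with $|\nabla^kb_t|\le C_kt^2\rho^{-3-k}$.

Radial parallel transport from $S$ gives $A=A_S+a_S$, where $a_S$ is smooth on the cover and vanishes on $S$. By (12), the bundle $\mathfrak g$ extends over $T^3\times X_t$ as $\mathbb R\oplus(N\otimes\mathcal R)$. Let $\hat A$ be the connection on it induced by $A_S$ and $B_t$.

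Let $\chi^t$ be a cutoff equal to 0 for $\rho\le\sqrt t$ and to 1 for $\rho\ge2\sqrt t$. Define
$$A_t=\hat A+\chi^t(a_S-b_t).$$
This equals $A$ for $\rho\ge2\sqrt t$, so it extends to $Y_t\setminus\gamma$. Near $S$,
$$|F_{A_t}|\le C\rho^{-2},\qquad\rho\,|A_t-\hat A|\le C(\rho^2+t).\tag{14}$$

Form $\mathcal X$, $\mathcal Y$, $\mathcal F_t$ and $\mathcal L_t$ from $(\psi_*,A_t)$. Near $S$, use the Eguchi–Hanson coordinate ρ as the scale function, with norms $W^1_{-1}$ in $\mathcal X$ and $W^0_{-2}$ in $\mathcal Y$. The rescaled balls have uniformly bounded geometry, and multiplication $W^1_{-1}\times W^1_{-1}\to W^0_{-2}$ is uniformly bounded. With (14), this shows that (6) holds with constants independent of $t$.

For $\rho\le2\sqrt t$ we have $F_{A_t}=F_{B_t}+O(1)$ and $F_{B_t}\wedge\psi_*=0$. In the rest of the replaced neighbourhood, $F_{A_t}\wedge\psi_*=O(t^4\rho^{-4})$. Elsewhere it vanishes. Hence
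$$\|\mathcal F_t(0;\psi_*)\|\le Ct.\tag{15}$$

### 5.3 Uniform invertibility

**Lemma 5.1.** *There are $\rho_1,C>0$ such that, for small $t$, every $b$ supported in $T^3\times\{\rho\le\rho_1\}$ satisfies $\|b\|_{W^1_{-1}}\le C\|L_{A_t}b\|_{W^0_{-2}}$.*

*Proof.* We first construct a supersolution. For a function $w$ of $x=\rho^2/t^2\in[1,\infty)$,
$$(-\Delta-4t^2\rho^{-4})w=4\rho^{-2}\,\mathcal Tw,\qquad\mathcal Tw=-\big((x^2-1)w'\big)'-w/x.$$
One computes
$$\mathcal Tx^{-k}=x^{-k}\big(k(1-k)-x^{-1}+k(1+k)x^{-2}\big).$$
For $k=1/\sqrt2$ the bracket is a perfect square, vanishing only at $x_0=1+\sqrt2$.

Choose a smooth $w_1$ that equals $x^{-1/2}$ for large $x$ and has $\mathcal Tw_1(x_0)>0$. For large $x$ we have $\mathcal Tw_1\ge\frac18x^{-1/2}$. So for small $\varepsilon>0$, the function $w=x^{-1/\sqrt2}+\varepsilon w_1$ satisfies $w\asymp x^{-1/2}$ and $\mathcal Tw\ge cw$ with $c>0$. Thus $W=w/t$ satisfies, uniformly in $t$,
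$$W\asymp\rho^{-1},\qquad(-\Delta-4t^2\rho^{-4})W\ge4c\,\rho^{-2}W.\tag{16}$$

We prove the estimate first for $\hat A$. Let $L_{\hat A}b=f$ with $\|f\|\le1$. By Lemma 2.1, we may assume that $b$ is smooth and supported in $\rho\le2\rho_1$, and that $|\nabla f|\le C\rho^{-3}$. Formula (1) and Kato's inequality give, where $b\ne0$,
$$(-\Delta-4t^2\rho^{-4}-C_0)|b|\le C\rho^{-3}.$$
Here $C_0$ bounds the contribution of $F_{A_S}$.

Choose $\rho_1$ with $C_0(2\rho_1)^2\le2c$. At a positive maximum of $|b|/W$, this inequality and (16) give $|b|/W\le C$. Interior estimates then bound $\|b\|_{W^1_{-1}}$. The constant stays bounded as $\rho_1$ decreases.

By (14), the operator $L_{A_t}-L_{\hat A}$ has norm $O(\rho_1^2+t)$ on these sections. It can be absorbed for small $\rho_1$ and $t$. ∎

**Proposition 5.2.** *For small $t$, the operator $\mathcal L_t$ is invertible, and $\|\mathcal L_t^{-1}\|$ is bounded independently of $t$.*

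*Proof.* Combine (8), Lemma 5.1 and interior estimates. They give (9) for $\mathcal L_t$, with a constant and a compact set $Y'\subset Y_0\setminus(\gamma\cup S)$ that are independent of $t$.

Suppose that $t_n\to0$, $\|y_n\|=1$ and $\mathcal L_{t_n}y_n\to0$. After passing to a subsequence, $v_n$ converges in $C^1$, and $b_n$ converges locally uniformly and weakly in $W^{1,8}_{\rm loc}$ on $Y_0\setminus(\gamma\cup S)$. The limit is non-zero by (9). It satisfies the hypotheses of Proposition 4.3, which is a contradiction.

So $\|y\|\le C\|\mathcal L_ty\|$ uniformly for small $t$. The index is zero by Proposition 3.1, so $\mathcal L_t$ is invertible. ∎

### 5.4 Conclusion

By Proposition 5.2 and (6), inequality (10) holds for $\mathcal F_t$, with $H=0$ and with $\varepsilon_0$ independent of $t$. Hence
$$y\mapsto y-\mathcal L_t^{-1}\mathcal F_t(y;\psi)$$
has Lipschitz constant at most $\frac14$ on the $\varepsilon_0$-ball. By (6) and (15), it moves the origin by at most $C(t+[\psi])$.

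There is therefore $\varepsilon_1>0$ such that, whenever $t+[\psi]<\varepsilon_1$, the map $\mathcal F_t(\cdot\,;\psi)$ has a zero with $\|y\|<\varepsilon_0/C_1$. If ψ is smooth and closed, Lemma 3.2 turns this zero into an FS-instanton on $(Y_t,\psi)$, singular along one smooth circle.

By (13), we can fix $t$ with $t+[\psi_t]<\varepsilon_1/2$. The conclusion then applies to the holonomy-G₂ structure $\psi_t$, and to every closed 4-form sufficiently $C^3$-close to it. This proves Theorem A. ∎
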